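\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pn}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}[section]
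\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Almost sure global solutions by arbitrarily weak Lie-transport noise for the 3D Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a single Lie-transport noise for which the Navier--Stokes equations on the three-dimensional torus, with the ordinary Laplacian, are globally well-posed with probability one, for initial data and body forces of any size. The noise coefficients are deterministic, periodic in time and as small as we wish in $C^\gamma$, for any given $\gamma<1/2$. The solution is a pathwise unique mild solution with continuous enstrophy, and it is the almost sure limit of the solutions driven by smooth truncations of the noise. We also show that finitely many smooth, time-independent and arbitrarily small noise fields give global existence and any prescribed decay rate, with high probability, on any ball of initial data. Both results rest on stochastic stretching. It leaves a first-order term in the It\^o--Stratonovich corrector when the amplitude tends to zero, and we turn oscillations of this term into viscosity and hyperviscosity.
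\end{abstract}

\tableofcontents

\section{Introduction}
Building on the scaling limit of Galeati \cite{Gal}, Flandoli and Luo \cite{FL} proved that a strong, high-frequency transport noise in the 3D vorticity equation suppresses blow-up with high probability. Their noise does not stretch vortex lines. The circulation-preserving model of Holm \cite{Holm} does, and it reads
\begin{equation}\label{SNS}\tag{SNS}
\dd\omega+\LL_u\omega\,\dd t+\sum_k\LL_{\sigma_k}\omega\circ\dd W^k=(\Delta\omega+f)\,\dd t,\qquad u=K[\omega],\qquad\text{on }\T^3 .
\end{equation}
Here $\LL_uv=u\cdot\nabla v-v\cdot\nabla u$, $K$ is the Biot--Savart operator, $f$ is the curl of a body force, the $\sigma_k$ are divergence-free and the $W^k$ are independent Brownian motions. Agresti, Butori and Luongo \cite{ABL} obtained the analogue of \cite{FL} for \eqref{SNS} with $\Delta$ replaced by a logarithmically stronger operator. For energy-preserving transport noise in the velocity equation, Agresti treated first small hyperviscosity \cite{A24} and then the Laplacian \cite{A26}.

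These theorems share three restrictions. The noise must be large, because its intensity is the source of the eddy viscosity. It is chosen after a bound on the data has been fixed. Finally, an event of positive probability is left uncontrolled. They therefore do not answer the question that motivates the subject (see \cite[Section 1.1]{ABL}): can a small random perturbation, fixed once and for all, remove the singularities? Our first result lifts the three restrictions together, with no hyperviscosity.

\begin{theorem}[Almost sure global solutions -- Informal statement]\label{inf1}
Let $\gamma<1/2$ and $\delta>0$. There are deterministic, time-periodic fields $\sigma_k(t,x)$ with
\[
\sup_t\sum_k\|\sigma_k(t)\|_{C^\gamma}^2\le\delta^2
\]
such that, for \emph{every} smooth initial datum and \emph{every} smooth force, \eqref{SNS} has a pathwise unique mild solution whose enstrophy is finite for all times with \emph{probability one}.
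\end{theorem}

The precise version is Theorem \ref{thm:main}. It also says that the noise can be chosen so that it barely changes the deterministic flow while that flow is of moderate size. If we accept a ball of data and a small exceptional event, the noise can be autonomous and smooth, and still arbitrarily weak.

\begin{theorem}[Enhanced dissipation by weak autonomous noise -- Informal statement]\label{inf2}
Let $f=0$, $\gamma<1/2$ and $M,\chi,\delta,\eps>0$. There are finitely many trigonometric polynomials $\sigma_k(x)$ with $\sum_k\|\sigma_k\|^2_{C^\gamma}\le\delta^2$ such that, whenever $\|\omega_0\|_{H^1}\le M$, the solution of \eqref{SNS} is global and decays like $e^{-\chi t}$ with probability at least $1-\eps$.
\end{theorem}

See Theorem \ref{thm:aut} for the precise version.

\subsection{Blow-up and Regularization by Noise}
Theorem \ref{inf1} covers situations in which the deterministic equation is known to break down. By a result of OpenAI, reproved by Lei and Ren \cite{LeiRen}, there is a smooth force for which the Navier--Stokes solution starting from rest stays in a fixed compact set and becomes unbounded in finite time. After rescaling, this example fits in $\T^3$. For the same force, the stochastic solution is almost surely global. We do not use \cite{LeiRen} in the proofs.

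Other multiplicative noises are known to prevent blow-up. Linear It\^o noise does so with high probability when it is large \cite{GHV}; see \cite{BK,JR} for recent results on degenerate and on pseudo-transport noise. Probability one has been reached with noise that grows superlinearly in a strong norm of the solution \cite{Bag,BMX}. In contrast, the noise in \eqref{SNS} is linear and local, and its coefficients do not see the solution.

Let us state the limits of Theorem \ref{inf1}. The noise is engineered, and it is tuned to the value of the viscosity. Each $\sigma_k(t,\cdot)$ is a trigonometric polynomial, but the dependence on $t$ is only measurable and the degree is unbounded. We do not claim that the It\^o--Stratonovich corrector is integrable in time. It is summed as a principal value, by switching the noise off when its degree exceeds $L$ and letting $L\to\infty$. Uniqueness holds among the mild solutions defined by this limit. We do not know whether an autonomous noise can give probability one.

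\subsection{Strategy of the proof}
If $\sum_k\sigma_k\otimes\sigma_k=2\nu\,\mathrm{Id}$, the corrector of \eqref{SNS} is $\nu\Delta\omega+\nabla\times(\alpha\omega)$, where the matrix $\alpha$ is bilinear in $\sigma$ and $\nabla\sigma$. The second term is due to stretching. It is the $\alpha$-effect of dynamo theory \cite{SKR}, which Butori and Luongo \cite{BL} derived, with constant $\alpha$, as a scaling limit of helical Lie-transport noise. In \cite{ABL} one has $\alpha=0$ and $\nu$ large. We work in the opposite regime.

\begin{enumerate}
\item (Vanishing noise gives an $\alpha$-effect.) Fields of frequency $n$ and amplitude $n^{-1/2}$ produce, exactly, any $\alpha(x)$ from a large class, with $\nu=O(1/n)$. The It\^o integral is then negligible.
\item (The $\alpha$-effect gives viscosity of both signs.) Kraichnan \cite{Kr} predicted that fluctuations of $\alpha$ change the effective diffusivity and may lower it. We use matrices of rank one. The associated operators are nilpotent, which makes the effect computable. Repeating the step on ever finer scales, in the spirit of \cite{ArV}, gives any large viscosity.
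\item (Two viscosities give hyperviscosity.) We cancel a large positive eddy viscosity by a negative one that acts at a coarser scale. The resulting multipliers have the form $e^{-y}(1+y)\approx 1-y^2/2$, with $y$ proportional to $\xi_i^2$. What remains is $-\mu\sum_i\partial_i^4$, with $\mu>0$ at our disposal. The emergence of higher-order operators from second-order systems has a precedent in elasticity \cite{CES}.
\item (Iteration.) A small hyperviscosity has little effect on solutions of moderate size, yet it prevents blow-up for all data \cite{Lions}. We add one, replace it by a weak noise, add a much smaller one, and so on. Stage $j$ protects data of size $j$ up to time $j$ with probability $1-2^{1-j}$, and later stages do not spoil this.
\end{enumerate}
Steps 2 and 3 are linear and deterministic. We transfer them to \eqref{SNS} through a cutoff, as in \cite{FL}, and through high integrability in time, as in \cite{A24,ABL}.

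\subsection{Structure of the paper}
Section \ref{sec:prelim} contains the setting and the precise statements. In Section \ref{sec:wp} we solve a class of equations with cutoff and study their dependence on the coefficients. Steps 1--3 are carried out in Section \ref{sec:limits}. The two theorems are proved in Sections \ref{sec:main} and \ref{sec:aut}. Appendix \ref{app} contains the proofs of two linear lemmas.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $\T^3=(\R/2\pi\Z)^3$. We write $H^a$ for the space of mean-zero, divergence-free fields with norm $\|v\|_{H^a}^2=\sum_{\xi\in\Z^3\setminus\{0\}}|\xi|^{2a}|\widehat v(\xi)|^2$. We fix
\[
r=\tfrac3{10},\quad \vartheta=\tfrac{99}{100},\quad p=200,\qquad X=H^r\subset V=H^{1/4}\subset Z=H^{r-1}\subset Y=H^{-1}.
\]
Note that $\vartheta p'<1$, where $p'$ is the conjugate exponent. Without loss of generality $\gamma\in(r,1/2)$. We set $|\sigma|_\gamma^2=\sum_k\|\sigma_k\|_{C^\gamma}^2$.

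For divergence-free fields, $\LL_uv=-\nabla\times(u\times v)$. Let $\NN(v)=-\LL_{K[v]}v$. The embeddings $H^{5/4}\subset L^{12}$ and $H^{1/4}\subset L^{12/5}$ give
\begin{equation}\label{eq:N}
\|\NN(v)-\NN(v')\|_Y\le C_0(\|v\|_V+\|v'\|_V)\|v-v'\|_V,\qquad \langle\NN(v),v\rangle_{H^{-1}}=0 .
\end{equation}
For a matrix field $\alpha$ let $A_\alpha v=\nabla\times(\alpha v)$. Since functions in $C^\gamma$ are multipliers on the Sobolev space of order $r$,
\begin{equation}\label{eq:AB}
\|A_\alpha v\|_Y\le\|\alpha\|_\infty\|v\|_X,\qquad \sum_k\|\LL_{\sigma_k}v\|_Z^2\le C|\sigma|_\gamma^2\|v\|_X^2 .
\end{equation}

The real Brownian motions $W^k$ are given on a filtered probability space satisfying the usual conditions. For $q\in\{2,p\}$, $\Lb^q_T$ is the space of progressively measurable elements of $L^q(\Omega\times(0,T);X)$. For $\lambda\ge0$, $\|v\|_{q,\lambda}$ denotes the norm of $e^{-\lambda t}v_t$ in this space. Finally,
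\[
\X_T=C([0,T];V)\cap L^p(0,T;X),\qquad \B_M=\{(\omega_0,f):\|\omega_0\|_X+\|f\|_{L^\infty(\R_+;Y)}\le M\}.
\]
The coefficients $\kappa,\mu,\alpha,\sigma$ below are always deterministic, measurable and $1$-periodic in $t\in\R$.

\subsection{Functional Analytic Setup}
A \emph{propagator} is a measurable family of bounded operators $S(t,s):Y\to X$, $s<t$, such that $S(t,t')S(t',s)=S(t,s)=S(t+1,s+1)$ and
\[
\pn{S}:=\sup_{0<t-s\le1}(t-s)^\vartheta\|S(t,s)\|_{Y\to X}<\infty .
\]
We write $S_n\to S$ if $\pn{S_n-S}\to0$. Propagators form a complete metric space. By the composition law, bounds and convergence extend to $t-s\le T$ for every $T$. The heat semigroup has the exponent $13/20$ in place of $\vartheta$, so this metric tolerates a loss of derivatives. The It\^o integral does not, and for it we use
\[
\G_S(s):=\sup_{0<t-s\le1}\max\big\{\|S(t,s)\|_{X\to X},\ (t-s)^{13/20}\|S(t,s)\|_{Y\to X}\big\},
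\]
where the supremum is over $t$.

For bounded functions $\kappa\ge1$ and $\mu\ge0$ of time, $\Theta[\kappa,\mu]$ is the propagator of $\kappa\Delta-\mu\sum_i\partial_i^4$. It is a Fourier multiplier bounded by $e^{-(t-s)|\xi|^2}$, so $\G_\Theta\le1$. Since $(t-s)^\vartheta|\xi|^{1+r}e^{-(t-s)|\xi|^2/2}\le C|\xi|^{-1/2}$, scalar multipliers $m_n(t,s;\xi)$ satisfy
\begin{equation}\label{eq:mult}
|m_n|\le Ce^{-(t-s)|\xi|^2/2}\ \text{ and }\sup_{0<t-s\le1}|m_n(t,s;\xi)|\to0\text{ for each }\xi\quad\Longrightarrow\quad\pn{m_n}\to0 .
\end{equation}

\begin{lemma}\label{lem:pert}
Let $S$ be a propagator and $\alpha(t,x)$ a bounded matrix field. There is a unique propagator $S^\alpha$ such that
\[
S^\alpha(t,s)-S(t,s)=\int_s^tS(t,t')A_{\alpha(t')}S^\alpha(t',s)\,\dd t'=\int_s^tS^\alpha(t,t')A_{\alpha(t')}S(t',s)\,\dd t' ,
\]
and $(S^\alpha)^{\alpha'}=S^{\alpha+\alpha'}$. Moreover:
\begin{enumerate}[label=(\alph*)]
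\item If $S_n\to S$, the $\alpha_n$ are uniformly bounded and $\|\alpha_n(t)-\alpha(t)\|_\infty\to0$ in measure on $[0,1]$, then $S_n^{\alpha_n}\to S^\alpha$.
\item If $S=\Theta[\kappa,\mu]^\alpha$, then $\G_S\le C$, and the maximum in the definition of $\G_S$ is at most $2$ for $t-s\le t_0$. The constants $C$ and $t_0>0$ depend only on a bound for $\|\alpha\|_\infty$.
\end{enumerate}
\end{lemma}

Given $S$ and $\sigma$, we define $\I\omega_0(t)=S(t,0)\omega_0$ and
\[
\D g(t)=\int_0^tS(t,s)g_s\,\dd s,\qquad \M v(t)=-\sum_k\int_0^tS(t,s)\LL_{\sigma_k(s)}v_s\,\dd W^k_s .
\]
A subscript indicates the propagator when necessary. By H\"older's inequality $\D$ maps $L^p(0,T;Y)$ into $L^\infty(0,T;X)$, and it depends continuously on $S$ in operator norm. By Young's inequality, its norm from $L^q(0,T;Y)$ to $L^q(0,T;X)$ with the weight $e^{-\lambda t}$ tends to $0$ as $\lambda\to\infty$, uniformly for bounded $\pn S$.

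\begin{lemma}\label{lem:stoch}
Let $\sup_t|\sigma(t)|_\gamma<\infty$ and $q\in\{2,p\}$.
\begin{enumerate}[label=(\alph*)]
\item There are $C_*=C_*(\gamma)$ and $C=C(\gamma,T,\pn S)$ such that
\[
\|\M v\|_{q,\lambda}\le C_*\big\||\sigma|_\gamma\G_S\,v\big\|_{q,\lambda}+Ce^{-\lambda}\big\||\sigma|_\gamma v\big\|_{q,\lambda}.
\]
\item For $\Theta=\Theta[\kappa,\mu]$ we have $\|\M_\Theta v\|_{L^p(\Omega;\X_T)}\le C\||\sigma|_\gamma v\|_{p,0}$, with $C$ independent of $T,\kappa,\mu$. If $\Theta_n\to\Theta$ are propagators of this form and $v\in\Lb^p_T$, then $\M_{\Theta_n}v\to\M_\Theta v$ in $L^p(\Omega;\X_T)$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix \ref{app}. We set $c_0=1/(4C_*)$.

\subsection{Main Results}
\begin{hypothesis}\label{hyp}
For each $t$, the $\sigma_k(t,\cdot)$ are real, mean-zero, divergence-free trigonometric polynomials, only finitely many of them are nonzero, and $\sum_k\sigma_k\otimes\sigma_k=2\nu(t)\,\mathrm{Id}$ for a number $\nu(t)\ge0$. Moreover, $\sup_t|\sigma(t)|_\gamma<\infty$.
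\end{hypothesis}

We have $\LL_\sigma^2v=\nabla\times[\sigma\times(v\cdot\nabla\sigma)-\sigma\times(\sigma\cdot\nabla v)]$. Under Hypothesis \ref{hyp}, $\sum_k\sigma_k\times(\sigma_k\cdot\nabla v)=2\nu\nabla\times v$. The It\^o--Stratonovich corrector is therefore
\begin{equation}\label{eq:corr}
\frac12\sum_k\LL_{\sigma_k}^2=\nu\Delta+A_\alpha,\qquad \alpha v=\frac12\sum_k\sigma_k\times(v\cdot\nabla\sigma_k).
\end{equation}
As usual, \eqref{SNS} stands for its It\^o form
\[
\dd\omega=\big[(1+\nu)\Delta\omega+A_\alpha\omega+\NN(\omega)+f\big]\dd t-\sum_k\LL_{\sigma_k}\omega\,\dd W^k .
\]
Let $\deg\sigma(t)$ be the largest modulus of a frequency present in $\sigma(t)$, with $\deg0=0$. If the degree is bounded in $t$, then $\alpha$ is bounded, and we call $\Theta[1+\nu,0]^\alpha$ the \emph{mean propagator} of $\sigma$. In general we consider the truncations $\sigma^L(t)=\sigma(t)\one_{\{\deg\sigma(t)\le L\}}$.

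\begin{definition}\label{def:sol}
A noise $\sigma$ satisfying Hypothesis \ref{hyp} is \emph{admissible} if the mean propagators of $\sigma^L$ converge as $L\to\infty$. The limit $S$ is the mean propagator of $\sigma$.

A \emph{local solution} of \eqref{SNS} is a stopping time $\tau$ together with an adapted process $\omega\in C([0,\tau);V)$ with the following property. There are stopping times $\tau_n\uparrow\tau$ such that $v_n=\omega\one_{[0,\tau_n)}$ is bounded in $V$, belongs to $\Lb^2_T$ for all $T$, and
\[
\omega=\I\omega_0+\D(f+\NN(v_n))+\M v_n\qquad\text{a.e. on }\{t<\tau_n\}.
\]
It is \emph{maximal} if $\sup_{t<\tau}\|\omega_t\|_V=\infty$ a.s.\ on $\{\tau<\infty\}$, and \emph{global} if $\tau=\infty$ a.s.
\end{definition}

For noise of bounded degree this is the ordinary mild formulation of a parabolic SPDE whose coefficients are smooth in space.

\begin{theorem}[Almost sure global solutions]\label{thm:main}
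Let $\gamma<1/2$, $\delta\in(0,1)$ and $M\in\N$. There is an admissible noise $\sigma$ with
\[
\sup_t|\sigma(t)|_\gamma\le\delta,\qquad |\{t\in[0,1]:\sigma(t)\ne0\}|\le\delta,
\]
such that the following holds for all $\omega_0\in H^{3/10}$ and $f\in L^\infty_{\rm loc}([0,\infty);H^{-1})$.
\begin{enumerate}[label=(\roman*)]
\item Equation \eqref{SNS} has a global solution $\omega$, and every local solution is a restriction of it. Almost surely,
\[
\omega\in C([0,\infty);H^{1/4})\cap L^p_{\rm loc}([0,\infty);H^{3/10}).
\]
For each $T$, the map $(\omega_0,f)\mapsto\omega\in\X_T$ is continuous in probability.
\item For each $L$, the equation with noise $\sigma^L$ has a unique maximal solution $(\omega^L,\tau^L)$. Almost surely, as $L\to\infty$, $\tau^L\to\infty$ and $\omega^L\to\omega$ in $\X_T$ for every $T$.
\item Suppose that $(\omega_0,f)\in\B_M$, that $T\le M$, and that the deterministic solution satisfies $\sup_{t\le T}\|\omega^{\rm det}_t\|_V\le M$. Then $\PP(\sup_{t\le T}\|\omega_t-\omega_t^{\rm det}\|_V>\delta)\le\delta$.
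\end{enumerate}
\end{theorem}

The parameter $M$ plays a role only in (iii).

\begin{theorem}[Enhanced dissipation by weak autonomous noise]\label{thm:aut}
Let $f=0$, $\gamma<1/2$ and $M,\chi,\delta,\eps>0$. There is a time-independent $\sigma$ satisfying Hypothesis \ref{hyp}, with $|\sigma|_\gamma\le\delta$, such that for $\|\omega_0\|_{H^1}\le M$ equation \eqref{SNS} has a unique maximal solution $(\omega,\tau)$, and
\[
\PP\Big(\tau=\infty\ \text{ and }\ \|\omega_t\|_{H^{1/4}}\le5e^{-\chi t}\|\omega_0\|_{H^1}\ \text{ for all }t\ge0\Big)\ge1-\eps .
\]
\end{theorem}

\begin{remark}
The mechanism stops at the exponent $1/2$. For $\gamma>1/2$, functions in $C^\gamma$ are multipliers on the Sobolev spaces of order $\pm1/2$. The corrector then has norm $O(|\sigma|_\gamma^2)$ from $H^{1/2}$ to $H^{-3/2}$, so it is a small perturbation of $\Delta$.
\end{remark}

\section{Well-Posedness Results}\label{sec:wp}
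We begin with uniqueness, in a form that covers all the noises we shall use.

\begin{lemma}\label{lem:uniq}
Suppose that, for each $T$ and all large $\lambda$, $\M$ has norm at most $1/3$ with respect to $\|\cdot\|_{2,\lambda}$. Then two local solutions with the same data agree up to the smaller of their lifetimes. The assumption holds if $|\sigma(s)|_\gamma\G_S(s)\le c_0$ for a.e.\ $s$.
\end{lemma}
\begin{proof}
Let $w=(\omega-\omega')\one_{[0,\tau_n\wedge\tau_n')}$. On $\{t<\tau_n\wedge\tau_n'\}$ we may stop all integrands at $\tau_n\wedge\tau_n'$, by locality of the It\^o integral. Then \eqref{eq:N} gives $\|w\|_{2,\lambda}\le(\frac13+o(1))\|w\|_{2,\lambda}$ as $\lambda\to\infty$, so $w=0$. The last assertion follows from Lemma \ref{lem:stoch}(a).
\end{proof}

\subsection{Regular systems with cutoff}
During the construction we need to vary the drift and the noise independently. A \emph{regular system} is a quadruple $\s=(\kappa,\mu,\alpha,\sigma)$ in which $\kappa\ge1$, $\mu\ge0$ and $\alpha$ are bounded, and $\sigma$ is a family of divergence-free trigonometric polynomials of bounded degree with $|\sigma(t)|_\gamma\le c_0$. Its propagator is $S=\Theta^\alpha$, where $\Theta=\Theta[\kappa,\mu]$. We call $\s$ \emph{physical} if $\mu=0$, $\sigma$ satisfies Hypothesis \ref{hyp}, $\kappa=1+\nu$, and $\alpha$ is given by \eqref{eq:corr}.

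Let $\pi_R$ be the projection onto the ball of radius $R$ in $V$, and let $\NN_R=\NN\circ\pi_R$. This map is bounded and Lipschitz from $V$ to $Y$, and $\NN_R(v)$ is a scalar multiple of $\NN(v)$. The equation with cutoff is
\begin{equation}\label{eq:cut}
\omega=\Psi(\omega):=\I\omega_0+\D(f+\NN_R(\omega))+\M\omega .
\end{equation}

\begin{proposition}\label{prop:cut}
Let $\s$ be regular and $(\omega_0,f)\in\B_M$. Equation \eqref{eq:cut} has a unique solution $\omega^{\s,R}\in\Lb^2_T$. It belongs to $L^p(\Omega;\X_T)$ and is a Lipschitz function of the data with values in that space. The set of solutions with data in $\B_M$ is relatively compact in $\Lb^p_T$.
\end{proposition}
\begin{proof}
Lemma \ref{lem:pert} and the (stochastic) Fubini theorem give
\begin{equation}\label{eq:Q}
\I=\Q\I_\Theta,\qquad\D=\Q\D_\Theta,\qquad\M=\Q\M_\Theta,\qquad\text{where }\Q=\mathrm{Id}+\D A_\alpha .
\end{equation}
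We apply Lemma \ref{lem:stoch}(a) to $\Theta$. For $q\in\{2,p\}$ and $\lambda\ge\lambda_0(T,\|\alpha\|_\infty)$ we obtain
\begin{equation}\label{eq:third}
\|\M v\|_{q,\lambda}\le\tfrac13\|v\|_{q,\lambda}.
\end{equation}
For large $\lambda$, $\Psi$ is thus a contraction of both $\Lb^2_T$ and $\Lb^p_T$.

For $g\in L^p(0,T;Y)$, the function $\D g=\D_\Theta(g+A_\alpha\D g)$ is bounded in $X$ and has continuous Fourier coefficients. Hence it is continuous in $V$. With \eqref{eq:Q} and Lemma \ref{lem:stoch}(b), this shows that $\Psi$ is Lipschitz from $\Lb^p_T$ to $L^p(\Omega;\X_T)$, jointly with the data. The second assertion follows.

Finally, the fixed point in $\Lb_T^p$ is a Lipschitz function of $\I_\Theta\omega_0+\D_\Theta f\in L^p(0,T;X)$. For data in $\B_M$, these functions are bounded in $L^p(0,T;H^{r+1/p})$, and each of their Fourier coefficients is uniformly Lipschitz in time. So they form a relatively compact subset of $L^p(0,T;X)$.
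\end{proof}

If $\s$ is physical, $\omega^{\s,R}$ is a local solution of \eqref{SNS} until its $V$-norm reaches $R$. By \eqref{eq:third} and Lemma \ref{lem:uniq}, these local solutions are consistent as $R$ varies, and they patch together to the unique maximal solution.

\begin{proposition}\label{prop:hyper}
Let $\s$ be regular, with $\mu$ equal to a positive constant. For all $M$ and $T$,
\[
\lim_{a\to\infty}\ \sup_{R}\ \sup_{(\omega_0,f)\in\B_M}\PP\Big(\sup_{t\le T}\|\omega^{\s,R}_t\|_V\ge a\Big)=0 .
\]
\end{proposition}
\begin{proof}
In the triple $H^{9/4}\subset V\subset H^{-7/4}$, every term of the equation is globally Lipschitz and of lower order than $\mu\sum_i\partial_i^4$. By \cite[Theorems 4.2.4 and 4.2.5]{LR}, there is a variational solution and It\^o's formula holds for its squared norm. This solution is also a mild one, so it equals $\omega=\omega^{\s,R}$. The constants below do not depend on $R$ or on the data in $\B_M$.

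The nonlinearity drops out of the balance for $\|\omega\|_{H^{-1}}^2$, by \eqref{eq:N}. Interpolation and Gr\"onwall's lemma give
\begin{equation}\label{eq:energy}
\EE\int_0^T\|\omega_t\|_{H^1}^2\,\dd t\le C .
\end{equation}
In the balance for $\|\omega\|_V^2$ we use $|\langle\NN_R(\omega)+f,\omega\rangle_V|\le(C_0\|\omega\|_V^2+M)\|\omega\|_{H^{3/2}}$. The dissipation controls $\|\omega\|^2_{H^{9/4}}$. Therefore $y=1+\|\omega\|_V^2$ satisfies $\dd y\le Cy^2\,\dd t+\dd(\text{local martingale})$, and $y_t\exp(-C\int_0^ty_s\,\dd s)$ is a nonnegative supermartingale. Its supremum is bounded in probability by Doob's inequality. So is $\int_0^Ty_s\,\dd s$, by \eqref{eq:energy}.
\end{proof}

\subsection{Dependence on the coefficients}
We compare regular systems by means of the pseudometric
\[
\dist(\s,\s')=\pn{S-S'}+\sum_{M,R\in\N}2^{-M-R}\min\Big\{1,\sup_{(\omega_0,f)\in\B_M}\|\omega^{\s,R}-\omega^{\s',R}\|_{L^p(\Omega;\X_M)}\Big\}.
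\]
For an integer $m\ge3$ we introduce the periodic sets of times
\[
O_m=\tfrac1m\Z+(0,2m^{-2}),\qquad I_m=\tfrac1m\Z+[m^{-2},2m^{-2}).
\]
The large oscillating coefficients will be placed in $I_m$. The first half of each interval of $O_m$ is a buffer, in which diffusion smooths out the effect of earlier noise.

\begin{proposition}\label{prop:cont}
Let $\s_n$ and $\s$ be regular systems that satisfy one of the following conditions.
\begin{enumerate}[label=(\Alph*)]
\item The $\alpha_n$ are uniformly bounded, $\|\alpha_n(t)-\alpha(t)\|_\infty+|\sigma_n(t)-\sigma(t)|_\gamma\to0$ in measure on $[0,1]$, and $\int_0^t(\kappa_n-\kappa)$ and $\int_0^t(\mu_n-\mu)$ tend to $0$ uniformly on $[0,1]$.
\item For some $m$, $(\kappa_n,\mu_n,\alpha_n)=(\kappa,\mu,\alpha)$ outside $I_m$, and $\sigma_n=\sigma$ vanishes on $O_m$. Moreover, $S_n\to S$.
\end{enumerate}
Then $\dist(\s_n,\s)\to0$. In addition,
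\begin{equation}\label{eq:G}
\G_{S_n}(s)\le\max\{2,\G_S(s)\}+o(1),
\end{equation}
uniformly over all $s$ in case (A), and over $s\notin O_m$ in case (B).
\end{proposition}
\begin{proof}
Fix $M$, $R$ and $T=M$. We first show that $S_n\to S$, that \eqref{eq:G} holds, and that
\begin{enumerate}[label=(\arabic*)]
\item $\I_n\to\I$ in operator norm from $X$ to $\X_T$;
\item $\M_n\to\M$ strongly as operators from $\Lb^p_T$ to $L^p(\Omega;\X_T)$;
\item for each large $\lambda$, $\M_n$ has norm at most $1/2$ with respect to $\|\cdot\|_{p,\lambda}$ once $n$ is large.
\end{enumerate}

\emph{Case (A).} By \eqref{eq:mult}, $\Theta_n\to\Theta$, and so $S_n\to S$ by Lemma \ref{lem:pert}(a). We get \eqref{eq:G} from Lemma \ref{lem:pert}(b) for $t-s\le t_0$, and from $S_n\to S$ for $t-s>t_0$.

The difference $\Theta_n(t,0)-\Theta(t,0)$ tends to $0$ in the norm $X\to V$ uniformly on $[0,T]$. It also tends to $0$ in the norm $X\to X$, boundedly, for each $t>0$. The operators $\Q_n-\Q$ tend to $0$ strongly from $L^p(0,T;X)$ to $\X_T$, and uniformly on bounded subsets of $L^\infty(0,T;X)$. Now (1) follows from \eqref{eq:Q}. So does (2), if we apply the estimate of Lemma \ref{lem:stoch}(b) to $\sigma_n-\sigma$ and its convergence statement to $\sigma$. Property (3) is \eqref{eq:third}.

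\emph{Case (B).} If $s\notin O_m$, then $S_n(t,s)=S(t,s)$ for $t-s\le m^{-2}$. Consequently
\[
\sup_{s\notin O_m}\ \sup_{0<t-s\le T}\|S_n(t,s)-S(t,s)\|_{Y\to X}\to0 .
\]
This gives \eqref{eq:G}, and also (1) because $0\notin O_m$. The set $[0,T]\setminus O_m$ is a finite union of intervals $[a,b]$, on each of which $S_n=S$. Hence
\[
(\M_n-\M)v(t)=-\sum_{[a,b]:\ b<t}(S_n-S)(t,b)\sum_k\int_a^bS(b,s)\LL_{\sigma_k(s)}v_s\,\dd W^k_s .
\]
Duhamel's formula shows that $\|S(b,s)\|_{Y\to Y}\le C$. So the stochastic integrals are bounded in $L^p(\Omega;Y)$ by $C\|v\|_{p,0}$, and $\M_n\to\M$ in operator norm. This gives (2) and, with \eqref{eq:third}, (3).

\emph{Conclusion.} Let $\omega_n$ and $\omega$ be the solutions with cutoff. By (1), (2), the convergence of $\D_n$ and the compactness in Proposition \ref{prop:cut}, we have $\Psi_n(\omega)\to\Psi(\omega)=\omega$ in $L^p(\Omega;\X_T)$, uniformly on $\B_M$. By (3), the $\Psi_n$ are $\frac34$-contractions for a fixed $\lambda$ and all large $n$. Thus $\|\omega_n-\omega\|_{p,\lambda}\le4\|\Psi_n(\omega)-\omega\|_{p,\lambda}\to0$. By (2) and the uniform boundedness principle, the $\Psi_n$ are uniformly Lipschitz from $\Lb_T^p$ to $L^p(\Omega;\X_T)$. Hence $\omega_n=\Psi_n(\omega_n)\to\omega$ in that space, uniformly on $\B_M$.
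\end{proof}

\section{Scaling Limits}\label{sec:limits}
We call a matrix field \emph{elementary} if it is a finite sum of terms $c\cos(Nx_i)\,e_j\otimes e_j$, with $c\in\R$, $N$ a positive even integer and $i,j\in\{1,2,3\}$.

\subsection{The \texorpdfstring{$\alpha$}{alpha}-effect of a vanishing noise}
\begin{lemma}\label{lem:real}
Let a finite set of elementary fields be given. For all large $n$ there is $\nu_n\in(0,C/n]$ with the following property. For each $\alpha$ in the set there is a time-independent $\sigma$ satisfying Hypothesis \ref{hyp} with $\nu=\nu_n$, whose matrix in \eqref{eq:corr} is $\alpha$, and such that
\[
\deg\sigma=3n,\qquad|\sigma|_\gamma\le Cn^{\gamma-1/2}.
\]
\end{lemma}
\begin{proof}
Let $k,l\in\Z^3\setminus\{0\}$, let $a\perp k$ and $b\perp l$ be real vectors, and let $w\in\R$. Consider the two fields given by the real and imaginary parts of
\[
\zeta=|w|^{1/2}\big(ae^{ik\cdot x}+i\operatorname{sgn}(w)\,be^{il\cdot x}\big).
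\]
They contribute $\operatorname{Re}(\zeta\otimes\bar\zeta)$ to $Q=\sum\sigma\otimes\sigma$, and $\frac12\operatorname{Re}(\bar\zeta\times\partial_j\zeta)$ to the $j$th column of $\alpha$. Explicitly, the contributions are
\begin{align*}
Q:&\quad |w|(a\otimes a+b\otimes b)+w(a\otimes b+b\otimes a)\sin((k-l)\cdot x),\\
\alpha:&\quad -\tfrac w2\,(a\times b)\otimes(k+l)\cos((k-l)\cdot x).
\end{align*}

First take $k=(n+N)e_1$, $l=ne_1$, and the two pairs $(a,b)=(e_2,e_3)$ and $(e_3,-e_2)$. Then $Q$ is constant and diagonal, and $\alpha=-w(2n+N)\cos(Nx_1)e_1\otimes e_1$.

Next take $k=(N/2,n,0)$, $l=(-N/2,n,0)$, and the two pairs
\[
(a,b)=\big(e_1-\tfrac N{2n}e_2,\ e_3\big)\quad\text{and}\quad\big(e_3,\ -e_1-\tfrac N{2n}e_2\big).
\]
Then $\alpha=2wn\cos(Nx_1)e_2\otimes e_2$, and $Q$ is a constant diagonal matrix plus
\[
-\frac{wN}n(e_2\otimes e_3+e_3\otimes e_2)\sin(Nx_1).
\]
We use this family twice, with $(n,w)$ replaced by $(n,-w)$ and by $(2n,2w)$. The oscillating parts of $Q$ cancel, and $\alpha=6wn\cos(Nx_1)e_2\otimes e_2$.

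A permutation of the axes affects these formulas at most by a sign. So every term of an elementary field is produced with $w=O(1/n)$, and the total $Q$ is constant, diagonal and $O(1/n)$. Choose $2\nu_n=O(1/n)$ strictly larger than all its entries, for all $\alpha$ in the given set. We complete $Q$ to $2\nu_n\mathrm{Id}$ with multiples of the pairs $e_i\cos(3nx_{i+1})$, $e_i\sin(3nx_{i+1})$, with indices modulo $3$. These pairs do not contribute to $\alpha$. The number of fields is independent of $n$, and each has amplitude $O(n^{-1/2})$.
\end{proof}

\subsection{Two nilpotent operators}\label{ss:words}
Let $F=A_{\cos(Nx_1)e_1\otimes e_1}$ and $G=A_{\cos(Nx_1)e_2\otimes e_2}$. They send a mode $ve^{i\xi\cdot x}$, with $v\perp\xi$, to the modes $\eta=\xi\pm Ne_1$, with amplitudes
\[
F:\ \tfrac i2v_1\,(0,\xi_3,-\xi_2),\qquad\qquad G:\ \tfrac i2v_2\,(-\xi_3,0,\eta_1).
\]
Consider a word in $F$ and $G$, possibly with scalar Fourier multipliers between the letters. Follow it along a path of frequencies from $\xi$ to $\eta$. The part $\xi'=(\xi_2,\xi_3)$ of the frequency never changes. We have three rules.
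\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} The word vanishes unless its letters alternate. Indeed $(Fv)_1=(Gv)_2=0$.
\item\label{W2} Each letter except the last contributes a factor of size at most $|\xi_3|$. The last contributes at most $|\xi'|$ if it is $F$, and at most $|\eta|$ if it is $G$. If the first letter is $F$, there is an additional factor $|\xi'|/|\xi|$, because $v\perp\xi$ implies $|v_1|\le|v||\xi'|/|\xi|$.
\item\label{W3} Along either of the two paths $\xi\to\xi\pm Ne_1\to\xi$, the operator $FG+GF$ acts as the scalar $\xi_3^2/4$. Indeed, since $v\perp\xi$,
\[
\xi_3v_2(0,\xi_3,-\xi_2)-\xi_3v_1(-\xi_3,0,\xi_1)=\xi_3^2\,v .
\]
\end{enumerate}

\subsection{Eddy viscosity and eddy hyperviscosity}
Fix $m\ge3$ and a bounded $\kappa\ge1$. For $\Lambda\ge1$, let $\kappa^\Lambda$ be equal to $\Lambda$ on $I_m$ and to $\kappa$ elsewhere. Let $\E_m$ be the vector space of $1$-periodic step functions of time that take elementary values and vanish outside $I_m$. The following proposition is the core of the paper.

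\begin{proposition}\label{prop:eddy}
\begin{enumerate}[label=(\roman*)]
\item If $1\le\Lambda<\Lambda'\le4\Lambda/3$, there are $\alpha_n\in\E_m$ such that $\Theta[\kappa^\Lambda,0]^{\alpha_n}\to\Theta[\kappa^{\Lambda'},0]$.
\item If $\mu_0>0$, there are $\Lambda_n\ge1$ and $\alpha_n\in\E_m$ such that $\Theta[\kappa^{\Lambda_n},0]^{\alpha_n}\to\Theta[\kappa^1,\mu_0\one_{I_m}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Divide each interval of $I_m$ into $3n$ \emph{cells} of length $h$. Set
\[
\text{in (i):}\quad b=3(1-\Lambda'/\Lambda)\in[-1,0);\qquad\text{in (ii):}\quad\Lambda=\Lambda_n=\Big(\frac{2\mu_0}{3h}\Big)^{1/2},\quad b=3(1-1/\Lambda).
\]
Let $\ell=\Lambda h$. In both cases $\ell\to0$ and $\ell^2/C\le h\le\ell$. Let $N$ be the smallest even integer above $\ell^{-1/2}\log(1/\ell)$, and put
\[
P=N^2\ell\sim\log^2(1/\ell),\qquad h_0=h/P,\qquad\text{so that }\Lambda h_0N^2=1 .
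\]
With $\theta=8/25\in(r,1/3)$, define $a_1$ and $a_2$ by
\[
a_2=N^{-1-\theta},\qquad\tfrac12(1-e^{-1})^2a_1a_2=b\ell .
\]
Then $|a_1|\le CPN^{\theta-1}$. Throughout the proof $n$ is large, and constants are independent of $n$.

The cells are given the types $1,2,3,1,2,3,\dots$ in turn. At the centre of each cell we place a \emph{burst}, made of three consecutive intervals of length $h_0$. In a cell of type $3$ we let $A_{\alpha_n}$ be equal to
\[
h_0^{-1}a_1F,\qquad h_0^{-1}a_2G,\qquad h_0^{-1}a_1F
\]
on these intervals. The other types are obtained by cyclic permutation of the axes. Outside the bursts, $\alpha_n=0$. Let $S_n=\Theta[\kappa^\Lambda,0]^{\alpha_n}$, and let $\bar S$ be the claimed limit.

\smallskip
\emph{Step 1. Inside a burst.} Let $[s,t]$ lie in a burst, say of type $3$, and write $S_n(t,s)=e^{\Lambda(t-s)\Delta}+D$. By \ref{W1}, the Duhamel series for $D$ contains only the words $F$, $G$, $GF$, $FG$ and $FGF$. Its matrix entries $D(\eta,\xi)$ vanish unless $\eta-\xi=jNe_1$ with $|j|\le3$. Put
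\[
y=\frac{t-s}{h_0}\le3,\qquad\iota=\frac N{N+|\xi|},\qquad\beta=\min\{|\xi|,|\eta|,N\},\qquad\varrho=\min\Big\{1,\frac{|\eta|}{|\xi|}\Big\}.
\]
Every frequency $\zeta$ on a path satisfies $|\zeta|^2\ge|\xi|^2/2-9N^2$. So the product of the heat factors is at most $Ce^{-y|\xi|^2/(2N^2)}$. The time integral attached to a letter gives at most $|a_i|y$, and $ye^{-y|\xi|^2/(12N^2)}\le C\iota$. We may therefore count $C|a_i|\iota$ for each letter and keep a factor $e^{-\Lambda(t-s)|\xi|^2/4}$.

By \ref{W2}, the five words have sizes at most
\[
\varrho|\xi'|,\qquad|\eta|,\qquad|\xi'||\eta|,\qquad|\xi'||\eta|,\qquad|\xi'|^2|\eta| .
\]
We also have $\iota|\xi'|\le\beta$, $\iota|\eta|\le3N\varrho$, $a_2N\le1$ and $|a_1|a_2N^2\le CP$. Hence
\[
|D(\eta,\xi)|\le C\varrho\,\big(P^2N^{\theta-1}\beta+N^{-\theta}\big)e^{-\Lambda(t-s)|\xi|^2/4}.
\]
For $a\in\{-1,r\}$ we have $\varrho\,(|\eta|/|\xi|)^a\le(4N/\beta)^r$. Since $(\beta/N)^{1-r}\le(\beta/N)^{1/3}$, it follows that
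\begin{equation}\label{eq:D}
\Big(\frac{|\eta|}{|\xi|}\Big)^a|D(\eta,\xi)|\le\delta_n\,\beta^{1/3}e^{-(t-s)|\xi|^2/4},\qquad\delta_n=C\big(P^2N^{\theta-1/3}+N^{r-\theta}\big)\to0 .
\end{equation}
The operator $D$ is a sum of seven shifted multipliers. Bounding $\beta$ by $|\xi|$, by $|\eta|$ and by $N$ in turn, we obtain
\begin{gather}
\|D\|_{H^{r+1/3}\to X}+\|D\|_{Y\to H^{-4/3}}\le C\delta_n,\label{eq:Dsmall}\\
\|S_n(t,s)\|_{X\to X}+\|S_n(t,s)\|_{Y\to Y}+(t-s)^{13/20}\|S_n(t,s)\|_{Y\to X}\le CN^{1/3}.\label{eq:Dbig}
\end{gather}

\smallskip
\emph{Step 2. A complete cell.} Only $FG$ and $GF$ can return to the initial frequency, and they carry the same time integral. By \ref{W3} and the choice of $a_1a_2$, the diagonal part of the propagator over a cell of type $i$ is the scalar
\[
m_i(\xi)=e^{-\ell|\xi|^2}\big(1+b\ell\xi_i^2\,w(\xi_{i+1}/N)\big),
\]
where
\[
w(y)=(1-e^{-1})^{-2}\int_0^1\!\!\int_0^1e^{-(z+z')}\cosh\big(2(z+z')y\big)\,\dd z\,\dd z',\qquad1\le w(y)\le e^{8y^2}.
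\]
For an off-diagonal entry we have $\max\{|\xi|,|\eta|\}\ge N/2$. Pure diffusion acts for a time at least $h/3$ on each side of the burst, so such an entry is at most $CNe^{-\ell(|\xi|^2+|\eta|^2)/3}$. The off-diagonal part thus has norm at most
\[
\epsilon_n=CN\ell^{-2}e^{-P/24}
\]
from $H^{-2}$ to $H^2$. This is smaller than any power of $\ell$.

\smallskip
\emph{Step 3. Products of cells.} Clearly $|m_i|\le Ce^{-h|\xi|^2/2}$. We claim that
\begin{equation}\label{eq:triple}
|m_1m_2m_3|\le e^{-3h|\xi|^2/2}\ \text{ for all }\xi,\qquad m_1m_2m_3=e^{-3h(\phi(\xi)+o(1))}\ \text{ for fixed }\xi,
\end{equation}
where $\phi=\Lambda'|\xi|^2$ in (i), and $\phi=|\xi|^2+\mu_0\sum_i\xi_i^4$ in (ii).

In (i) we have $|m_1m_2m_3|\le\exp(-(2-8/P)\ell|\xi|^2)$ and $(3-b)\ell=3h\Lambda'$, which gives the claim.

In (ii) we have $b\in[1,3]$ and $(3-b)\ell=3h$. With $y_i=b\ell\xi_i^2$,
\[
\log(m_1m_2m_3)=-3h|\xi|^2-\sum_i\big(y_i-\log(1+y_i)\big)+\sum_i\log\Big(1+\frac{y_i}{1+y_i}\big(w(\xi_{i+1}/N)-1\big)\Big).
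\]
Let $J=\ell|\xi|^2\min\{1,\ell|\xi|^2\}$. The first sum is at least $J/C$. The second lies between $0$ and $CJ/P$: for $|\xi|\le N$ use $w-1\le C|\xi|^2/N^2$, and for $|\xi|>N$ use $\log w\le8|\xi|^2/N^2$. Since $P\to\infty$, the second sum is negligible compared with the first, uniformly in $\xi$. For fixed $\xi$, the first is asymptotic to $\frac92\ell^2\sum_i\xi_i^4=3h\mu_0\sum_i\xi_i^4$. This proves \eqref{eq:triple}.

Now let $0\le t'-s'\le1$, with neither $s'$ nor $t'$ in the interior of a cell. Let $\mathsf m(t',s')$ be the multiplier obtained from $S_n(t',s')$ by keeping only the diagonal part in each cell. At most four cells in $[s',t']$ are not part of a complete triple. Hence $|\mathsf m(t',s';\xi)|\le Ce^{-(t'-s')|\xi|^2/2}$. There are at most $1/h\le C\ell^{-2}$ cells in $[s',t']$. Expanding the product in the off-diagonal parts, we get
\begin{equation}\label{eq:middle}
\|S_n(t',s')-\mathsf m(t',s')\|_{H^{-2}\to H^2}\le C\big((1+C\epsilon_n)^{1/h}-1\big)\to0 .
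\end{equation}

\smallskip
\emph{Step 4. Conclusion.} Let $0<t-s\le1$. The interval $[s,t]$ consists of a possibly empty interval $[s',t']$ as above and at most two incomplete cells.

Suppose first that $t-s\le4h$. Then $S_n(t,s)$ is a product of at most seven factors. At most two of them are pieces of bursts, which obey \eqref{eq:Dbig}. The others are heat operators or $S_n(t',s')$, which obey \eqref{eq:Dbig} without the factor $N^{1/3}$. We pass from $Y$ to $X$ in the longest factor and find
\[
(t-s)^\vartheta\|S_n(t,s)\|_{Y\to X}\le CN^{2/3}h^{17/50}\le CN^{2/3-17/25}P^{17/50}\to0 .
\]
The same bound holds for $\bar S$.

Suppose now that $t-s>4h$, so that $t'-s'\ge(t-s)/2$. By Step 3,
\[
\|S_n(t',s')\|_{H^{-4/3}\to H^{r+1/3}}\le C(t-s)^{-59/60},\qquad\text{and }\tfrac{59}{60}<\vartheta .
\]
By \eqref{eq:Dsmall} and \eqref{eq:middle}, we can drop $D$ in the two incomplete cells and replace $S_n(t',s')$ by $\mathsf m(t',s')$. The error from $Y$ to $X$ is $o(1)(t-s)^{-\vartheta}$. What remains is the multiplier
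\[
e^{-\Lambda(t-t'+s'-s)|\xi|^2}\,\mathsf m(t',s';\xi).
\]
It is bounded by $Ce^{-(t-s)|\xi|^2/2}$. For fixed $\xi$ it converges to the symbol of $\bar S(t,s)$ uniformly in $(s,t)$, by \eqref{eq:triple} and because $\Lambda h\to0$. We conclude by \eqref{eq:mult}.
\end{proof}

\begin{corollary}\label{cor:hyper}
Suppose that $\kappa=1$ on $I_m$. For every bounded $\alpha$ and every $\mu_0>0$ there are $\alpha_n\in\E_m$ such that
\[
\Theta[\kappa,0]^{\alpha+\alpha_n}\to\Theta[\kappa,\mu_0\one_{I_m}]^\alpha .
\]
\end{corollary}
\begin{proof}
Let $\mathcal C$ be the closure of $\{\Theta[\kappa,0]^{\alpha'}:\alpha'\in\E_m\}$. By Lemma \ref{lem:pert}, $\mathcal C$ is invariant under $S\mapsto S^{\alpha'}$ for each $\alpha'\in\E_m$. Given $\Lambda\ge1$, finitely many applications of Proposition \ref{prop:eddy}(i) therefore show that $\Theta[\kappa^\Lambda,0]\in\mathcal C$. By part (ii), $\Theta[\kappa,\mu_0\one_{I_m}]\in\mathcal C$. It remains to perturb by $\alpha$, using Lemma \ref{lem:pert}(a).
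\end{proof}

\section{Almost sure global solutions -- Proof of Theorem \ref{thm:main}}\label{sec:main}
\subsection{Construction of the noise}
We may assume that $\delta\le c_0$. We construct physical systems $\s_j=(\kappa_j,0,\alpha_j,\sigma^{(j)})$, with propagators $S_j$, such that $\alpha_j$ is a step function with elementary values. Along with them we choose tolerances $\eps_j,\eta_j>0$. We start from the deterministic equation:
\[
\s_0=(1,0,0,0),\qquad\eps_0=2^{-2M-5}\delta^2,\qquad\eta_0=\delta .
\]
Given $\s_{j-1}=(\kappa,0,\alpha,\sigma)$, stage $j$ has five steps.

\smallskip
\emph{Step 1. Add hyperviscosity.} By Proposition \ref{prop:cont}(A), there is a constant $\mu_j>0$ such that $\mathfrak a_j=(\kappa,\mu_j,\alpha,\sigma)$ satisfies $\dist(\s_{j-1},\mathfrak a_j)\le\eps_{j-1}$. By Proposition \ref{prop:hyper}, there is an integer $R_j$ such that
\begin{equation}\label{eq:Rj}
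\sup_{(\omega_0,f)\in\B_j}\PP\Big(\sup_{t\le j}\|\omega_t^{\mathfrak a_j,R_j}\|_V\ge R_j-1\Big)\le2^{-j}.
\end{equation}
Set $\eps_j=\min\{\eps_{j-1}/2,\ 2^{-2j-R_j-3}\}$.

\smallskip
\emph{Step 2. Concentrate it in time.} Let $\kappa'$ be equal to $1$ on $O_m$ and to $\kappa$ elsewhere, and let $\sigma'=\sigma\one_{\R\setminus O_m}$. As $m\to\infty$, the systems
\[
\mathfrak b_j=(\kappa',\ m\mu_j\one_{I_m},\ \alpha,\ \sigma')
\]
converge to $\mathfrak a_j$ in the sense of Proposition \ref{prop:cont}(A). Fix $m$ so large that $\dist(\mathfrak a_j,\mathfrak b_j)\le\eps_j$ and that $O^j:=O_m$ satisfies
\begin{equation}\label{eq:Oj}
|O^j\cap[0,1]|=2/m\le2^{-j}\min_{i<j}\eta_i .
\end{equation}

\smallskip
\emph{Step 3. Replace it by an $\alpha$-effect.} By Corollary \ref{cor:hyper} and Proposition \ref{prop:cont}(B), there is $\alpha'\in\E_m$ such that
\[
\mathfrak c_j=(\kappa',\ 0,\ \alpha_j,\ \sigma'),\qquad\alpha_j:=\alpha+\alpha',
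\]
satisfies $\dist(\mathfrak b_j,\mathfrak c_j)\le\eps_j$.

\smallskip
\emph{Step 4. Produce the $\alpha$-effect by noise.} Apply Lemma \ref{lem:real} to the finitely many values of $\alpha_j$ on $O^j$. For $t\in O^j$, let $\sigma^{(j)}(t)$ be the noise associated with $\alpha_j(t)$, and let $\kappa_j(t)=1+\nu_n$. Outside $O^j$ we keep $\sigma$ and $\kappa$; there $\alpha_j=\alpha$. For large $n$ the resulting system $\s_j$ is physical. As $n\to\infty$ it converges to $\mathfrak c_j$ in the sense of Proposition \ref{prop:cont}(A).

By Lemma \ref{lem:pert}(b), $\G_{S_j}\le C_j$ for some $C_j\ge2$ that is independent of $n$. Fix $n=n_j>n_{j-1}$ (with $n_0=0$) so large that $\dist(\mathfrak c_j,\s_j)\le\eps_j$ and
\begin{equation}\label{eq:amp}
|\sigma^{(j)}(t)|_\gamma\le\delta/(C_j+1)\qquad\text{for }t\in O^j .
\end{equation}
In each of Steps 1--4 we also go far enough along the sequence that the error in \eqref{eq:G} is at most $2^{-j-2}$. This ensures that
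\begin{equation}\label{eq:Gj}
\G_{S_j}(s)\le\max\{2,\G_{S_{j-1}}(s)\}+2^{-j}\qquad\text{for }s\notin O^j .
\end{equation}

\smallskip
\emph{Step 5. Prepare the truncation.} For a measurable $1$-periodic set $E$, let $\s_j^E$ be the physical system with noise $\sigma^{(j)}\one_{\R\setminus E}$. By Proposition \ref{prop:cont}(A), there is $\eta_j>0$ such that
\begin{equation}\label{eq:eta}
|E\cap[0,1]|\le\eta_j\quad\Longrightarrow\quad\dist(\s_j^E,\s_j)\le2^{-j}.
\end{equation}
This completes stage $j$.

\smallskip
By \eqref{eq:Oj}, almost every $t$ lies in only finitely many $O^j$. For such $t$ the sequence $\sigma^{(j)}(t)$ is eventually constant, and we call its limit $\sigma(t)$. On the remaining null set we put $\sigma=0$. Then $\sigma$ satisfies Hypothesis \ref{hyp} and the two smallness conditions of the theorem.

\subsection{Proof of Theorem \ref{thm:main}}
\emph{Admissibility.} The increments of the chain $\s_0,\mathfrak a_1,\mathfrak b_1,\mathfrak c_1,\s_1,\mathfrak a_2,\dots$ are summable. More precisely, for $i\ge j\ge1$,
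\begin{equation}\label{eq:cauchy}
\dist(\s_0,\s_i)\le8\eps_0,\qquad\dist(\mathfrak a_j,\s_i)\le8\eps_j,\qquad\dist(\s_j,\s_i)\le8\eps_j .
\end{equation}
In particular $S_j\to S$ for some propagator $S$. If $j$ is the last index with $t\in O^j$, then $\deg\sigma(t)=3n_j$. So for $3n_j\le L<3n_{j+1}$, the truncation $\sigma^L$ is the noise of
\[
\tilde\s_j:=\s_j^{E_j},\qquad E_j=\bigcup_{i>j}O^i .
\]
By \eqref{eq:Oj} and \eqref{eq:eta}, $\dist(\tilde\s_j,\s_j)\le2^{-j}$. Hence $\sigma$ is admissible, with mean propagator $S$.

\smallskip
\emph{Uniqueness.} Fix $j$ and $s$. Suppose that $i\le j$ is the last index with $s\in O^i$. Then $\sigma^{(j)}(s)=\sigma^{(i)}(s)$, and $\G_{S_j}(s)\le C_i+1$ by \eqref{eq:Gj}. If there is no such index, as happens for $s=0$, then $\sigma^{(j)}(s)=0$ and $\G_{S_j}(s)\le3$. With \eqref{eq:amp} we obtain
\begin{equation}\label{eq:unif}
|\sigma^{(j)}(s)|_\gamma\,\G_{S_j}(s)\le c_0\quad\text{for all }s,\qquad\G_{S_j}(0)\le3 .
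\end{equation}
Since $\G_S\le\liminf_j\G_{S_j}$, we have $|\sigma|_\gamma\G_S\le c_0$ a.e. Lemma \ref{lem:uniq} gives uniqueness.

\smallskip
\emph{Existence.} By causality we may assume that $f\in L^\infty(\R_+;Y)$. Then $(\omega_0,f)\in\B_j$ for all large $j$. Let $R\in\N$. By \eqref{eq:cauchy}, $\omega^{\s_j,R}$ converges to a process $\omega^R$ in $L^p(\Omega;\X_T)$, for every $T$ and uniformly on bounded sets of data.

We pass to the limit in \eqref{eq:cut} in the space $\Lb^2_T$. For $t>0$ we have $S_j(t,0)\omega_0\to S(t,0)\omega_0$ in $X$, boundedly by \eqref{eq:unif}. The operators $\D_j$ converge in norm. The $\M_j$ are uniformly bounded on $\Lb^2_T$, by \eqref{eq:unif} and Lemma \ref{lem:stoch}(a). They converge strongly to $\M$ by It\^o's isometry and dominated convergence. Indeed, the integrands converge a.e., and by \eqref{eq:unif} the majorant \eqref{eq:major} can be taken independent of $j$.

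Thus $\omega^R$ solves \eqref{eq:cut} for the pair $(S,\sigma)$. Until its $V$-norm reaches $R$, it is a local solution of \eqref{SNS}. By uniqueness, these local solutions patch together to a maximal solution $(\omega,\tau)$.

\smallskip
\emph{Absence of blow-up.} We have $8\eps_j\le2^{-j}2^{-j-R_j}$. So \eqref{eq:cauchy} and the definition of $\dist$ give
\[
\sup_{(\omega_0,f)\in\B_j}\|\omega^{R_j}-\omega^{\mathfrak a_j,R_j}\|_{L^p(\Omega;\X_j)}\le2^{-j}.
\]
With \eqref{eq:Rj} and Markov's inequality, we get for all data in $\B_j$
\begin{equation}\label{eq:final}
\PP(\tau<j)\le\PP\Big(\sup_{t\le j}\|\omega_t^{R_j}\|_V\ge R_j\Big)\le2^{1-j}.
\end{equation}
Letting $j\to\infty$ shows that $\tau=\infty$ almost surely.

On bounded sets of data, $\omega^R\in L^p(\Omega;\X_T)$ is a uniform limit of Lipschitz functions of the data, so it is continuous. Since \eqref{eq:final} is uniform on $\B_j$, $\omega$ is continuous in probability. This proves (i).

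\smallskip
\emph{Truncations.} For fixed $R$ and $T$, the distances from $\omega^{\tilde\s_j,R}$ to $\omega^R$ in $L^p(\Omega;\X_T)$ are summable in $j$. Hence, almost surely, $\omega^{\tilde\s_j,R}\to\omega^R$ in $\X_T$ for all $R,T\in\N$. Given such a sample and $T$, choose $R>\sup_{t\le T}\|\omega_t\|_V$. Then $\omega^R=\omega$ on $[0,T]$. For large $j$, the $V$-norm of $\omega^{\tilde\s_j,R}$ stays below $R$ on $[0,T]$. On that interval it therefore coincides with the maximal solution driven by $\sigma^L$, for $3n_j\le L<3n_{j+1}$. This proves (ii).

\smallskip
\emph{Closeness to the deterministic flow.} Take $R=M+2$. Under the assumptions of (iii), $\omega^{\s_0,R}=\omega^{\rm det}$ on $[0,T]$. By \eqref{eq:cauchy} and the choice of $\eps_0$,
\[
\|\omega^R-\omega^{\s_0,R}\|_{L^p(\Omega;\X_M)}\le\delta^2 .
\]
So with probability at least $1-\delta$, $\omega^R$ stays within $\delta$ of $\omega^{\rm det}$ on $[0,T]$. On that event the cutoff is inactive and $\omega^R=\omega$. \qed

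\section{Enhanced dissipation -- Proof of Theorem \ref{thm:aut}}\label{sec:aut}
In this section all coefficients are independent of time, so propagators are semigroups $S(t)$. There is no buffer after $t=0$. To control the initial datum we use the stronger norm
\[
\pn S_*=\pn S+\sup_{0<t\le1}\|S(t)\|_{H^1\to X}.
\]
By the second identity in Lemma \ref{lem:pert}, the map $S\mapsto S^\alpha$ is continuous for this norm too.

\subsection{Eddy viscosity from a steady \texorpdfstring{$\alpha$}{alpha}-effect}
\begin{proposition}\label{prop:steady}
For every $\Lambda\ge1$, the semigroup $e^{t\Lambda\Delta}$ is a limit, in $\pn\cdot_*$, of semigroups $e^{t(\Delta+A_\alpha)}$ with $\alpha$ elementary.
\end{proposition}
\begin{proof}
Let $\mathcal K=\sum_i\kappa_i\partial_i^2$ with $1\le\kappa_i\le\Lambda$. With $F$ and $G$ as in Section \ref{ss:words}, set
\[
A_N=-2b\kappa_1N^{3/2}F+N^{1/2}G .
\]
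We shall find $b_\Lambda>0$ such that, for $0<b\le b_\Lambda$,
\begin{equation}\label{eq:steady}
\pn{e^{t(\mathcal K+A_N)}-e^{t(\mathcal K+b\partial_3^2)}}_*\to0\qquad\text{as }N\to\infty .
\end{equation}
The same then holds for the other two axes. The closure of the family $e^{t(\Delta+A_\alpha)}$ is invariant under elementary perturbations, as in Corollary \ref{cor:hyper}. So finitely many applications of \eqref{eq:steady} lead from $\Delta$ to $\Lambda\Delta$.

For $|\arg z|\le3\pi/4$, the symbol of $R_z=(z-\mathcal K)^{-1}$ is at most $C/(|z|+|\xi|^2)$ in modulus. We estimate $R_z(A_NR_z)^k$ for $k\ge1$. It is a sum over two alternating words and $2^k$ paths $\xi=\zeta_0,\dots,\zeta_k=\eta$. By \ref{W2}, each interior frequency contributes $C|\xi_3|/|\zeta_i|^2$. Of two consecutive frequencies, one has modulus at least $N/2$. So two consecutive interior frequencies contribute at most $CN^{-2}$.

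Leaving out the two outer resolvents, each term is therefore bounded by $C(Cb)^{(k-1)/2}$ times
\[
N^{3/2}\frac{|\xi'|^2}{|\xi|}+N^{1/2}|\eta|\quad(k\text{ odd}),\qquad\quad N^2\frac{|\xi'|^2}{|\zeta_1|^2}\max\Big\{1,\frac{|\eta|}{|\xi|}\Big\}\quad(k\text{ even}).
\]
The outer resolvents and the Sobolev weights contribute at most $C\rho(z)|\eta|^{-8/5}|\xi|^{-1}$. Here $\rho(z)=(1+|z|)^{-1/20}$ for the norm $Y\to X$, and $\rho(z)=(1+|z|)^{-21/20}$ for the norm $H^1\to X$. We multiply the displayed quantities by $|\eta|^{-8/5}|\xi|^{-1}$ and use $|\xi'|\le|\zeta_i|$ for all $i$. There are three cases.
\begin{itemize}
\item If $k$ is odd, then $\max\{|\xi|,|\eta|\}\ge N/2$, and the product is at most $CN^{-1/10}$.
\item If $k$ is even and $|\zeta_1|<N/2$, then $|\xi|,|\eta|\ge N/2$, and the product is at most $CN^{-3/5}$.
\item If $k$ is even and $|\zeta_1|\ge N/2$, the product is at most $C\max\{|\xi|,|\eta|\}^{-3/5}$.
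\end{itemize}
For small $b$, the series $\sum_{k\ge0}R_z(A_NR_z)^k$ thus converges geometrically in both norms, uniformly in $N$. Its sum is bounded by $C\rho(z)$. The sum is a right inverse of $z-\mathcal K-A_N:H^1\to H^{-1}$. This operator is Fredholm of index zero, so the sum is its inverse.

Now fix $z$ and $k$, and let $N\to\infty$. By the three bounds above, the entries with $\eta\ne\xi$ tend to $0$ uniformly, and the diagonal entries with $|\xi|$ large are uniformly small. For fixed $\xi=\eta$, only the paths that return to $\xi$ at every second step survive, since any other path has an additional factor $N^{-2}$. By \ref{W3}, each excursion contributes
\[
-2b\kappa_1N^2\,\frac{\xi_3^2}4\sum_\pm R_z(\xi\pm Ne_1)\longrightarrow-b\xi_3^2 .
\]
Hence $(z-\mathcal K-A_N)^{-1}\to(z-\mathcal K-b\partial_3^2)^{-1}$ in both norms.

Both semigroups are analytic, and they are given by Cauchy integrals of $e^{tz}$ times the resolvent over the rays $\arg z=\pm3\pi/4$. On these rays $|e^{tz}|\le1$ and, for $t\le1$, $t^\vartheta|e^{tz}|\le C(1+|z|)^{-\vartheta}$. Since $\vartheta+\frac1{20}>1$, dominated convergence gives \eqref{eq:steady}.
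\end{proof}

\subsection{Proof of Theorem \ref{thm:aut}}
Let $R=6M$, and let $\eta\in(0,e^{-\chi-1})$ be a number to be fixed below. For $\Lambda\ge\max\{1,\chi\}$ we have $\pn{e^{t\Lambda\Delta}}\le\Lambda^{-13/20}$ and $\|e^{t\Lambda\Delta}\|_{H^1\to X}\le e^{-\chi t}$. By Proposition \ref{prop:steady}, there is an elementary $\alpha$ such that $S(t)=e^{t((1+\nu)\Delta+A_\alpha)}$ satisfies
\[
\pn S<\eta,\qquad\sup_{0<t\le1}e^{\chi t}\|S(t)\|_{H^1\to X}<2
\]
for $\nu=0$. By continuity the same holds for all small $\nu>0$. For $t=j+t'$, with $j\ge0$ an integer and $t'\in(0,1]$, the semigroup law gives
\begin{equation}\label{eq:decay}
\|S(t)\|_{Y\to X}\le\eta^{j+1}(t')^{-\vartheta},\qquad e^{\chi t}\|S(t)\|_{H^1\to X}\le2e^{-j}.
\end{equation}
So $e^{\chi t}\|S(t)\|_{Y\to X}$ has norm at most $C_\chi\eta$ in $L^1(\R_+)$ and in $L^{p'}(\R_+)$. We fix $\eta$ with $C_0RC_\chi\eta\le1/2$, and then $\alpha$.

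Let $\sigma$ be the noise given by Lemma \ref{lem:real} for this $\alpha$ and a large $n$. It defines a physical system with propagator $S$, where $\nu=\nu_n$. Put $\Theta'(t)=e^{-\chi t}e^{t(1+\nu)\Delta}$. As in \eqref{eq:Q}, $\M=(\mathrm{Id}+\D(A_\alpha+\chi))\M_{\Theta'}$. Lemma \ref{lem:stoch}(b) and \eqref{eq:decay} give
\begin{equation}\label{eq:Mchi}
\|e^{\chi t}\M v\|_{L^p(\Omega;\X_T)}\le C_1|\sigma|_\gamma\|e^{\chi t}v\|_{\Lb^p_T},
\end{equation}
with $C_1$ independent of $T$ and $n$. We take $n$ so large that $|\sigma|_\gamma\le\min\{\delta,1/(4C_1)\}$.

Let $\omega^R$ solve \eqref{eq:cut}. We have $\|\NN_R(v)\|_Y\le C_0R\|v\|_V$. By Young's inequality, \eqref{eq:decay} and \eqref{eq:Mchi},
\[
\|e^{\chi t}\omega^R\|_{\Lb^p_T}\le4\|\omega_0\|_{H^1}+\big(\tfrac12+\tfrac14\big)\|e^{\chi t}\omega^R\|_{\Lb^p_T}.
\]
The left-hand side is finite, so it is at most $16\|\omega_0\|_{H^1}$ for every $T$. Hence the random variable $\Xi=\sup_{t\ge0}e^{\chi t}\|\M\omega^R(t)\|_V$ satisfies
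\[
\|\Xi\|_{L^p(\Omega)}\le16C_1|\sigma|_\gamma\|\omega_0\|_{H^1}.
\]
Estimating \eqref{eq:cut} pathwise in the same way, we obtain
\[
\sup_{t\ge0}e^{\chi t}\|\omega^R_t\|_V\le4\|\omega_0\|_{H^1}+2\Xi .
\]
For $n$ large, independently of $\omega_0$, Markov's inequality gives $2\Xi\le\|\omega_0\|_{H^1}$ with probability at least $1-\eps$. On this event $\|\omega^R_t\|_V\le5e^{-\chi t}\|\omega_0\|_{H^1}<R$ for all $t$. The cutoff is then never active, so $\tau=\infty$ and $\omega=\omega^R$. \qed

\appendix
\section{Technical results}\label{app}
\subsection{Proof of Lemma \ref{lem:pert}}
We iterate the Volterra equation. For $t-s\le1$, the term with $k$ factors $A_\alpha$ is bounded from $Y$ to $X$ by
\[
\pn S^{k+1}\|\alpha\|_\infty^k\,\frac{\Gamma(1-\vartheta)^{k+1}}{\Gamma((k+1)(1-\vartheta))}\,(t-s)^{k(1-\vartheta)-\vartheta},
\]
and similarly on longer intervals. The series therefore converges in $\pn\cdot$, uniformly for bounded $\pn S$ and $\|\alpha\|_\infty$, and it solves both equations. The same bound gives uniqueness. The composition law and the identity $(S^\alpha)^{\alpha'}=S^{\alpha+\alpha'}$ follow from uniqueness.

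For (a), note that $\alpha_n\to\alpha$ in $L^p(0,1;L^\infty)$. Since $\vartheta p'<1$, H\"older's inequality gives
\[
\int_s^t(t-t')^{-\vartheta}g(t')(t'-s)^{-\vartheta}\,\dd t'\le C\|g\|_{L^p(s,t)}(t-s)^{-\vartheta}\qquad\text{for }t-s\le1 .
\]
So each term of the series converges, and (a) follows.

For (b), we repeat the first estimate with $13/20$ in place of $\vartheta$, using $\G_\Theta\le1$. Both quantities in the definition of $\G_S$ are then at most $1+C(t-s)^{7/20}$, where $C$ depends only on a bound for $\|\alpha\|_\infty$. \qed

\subsection{Proof of Lemma \ref{lem:stoch}}
(a) Let $\varphi(y)=\min\{1,y^{-1-r}\}$, a decreasing integrable function on $\R_+$. Put
\[
g_\xi(s)=|\xi|^{2r-2}\sum_k\big|\widehat{\LL_{\sigma_k(s)}v_s}(\xi)\big|^2 ,\qquad\text{so that}\quad\sum_\xi g_\xi(s)\le C|\sigma(s)|^2_\gamma\|v_s\|_X^2
\]
by \eqref{eq:AB}. Let $t-s\le1$, and split $\LL_{\sigma_k}v_s$ at the frequency $(t-s)^{-1/2}$. We use the bound $X\to X$ on the low part and the bound $Y\to X$ on the high part. This gives
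\begin{equation}\label{eq:major}
\sum_k\|S(t,s)\LL_{\sigma_k(s)}v_s\|_X^2\le2\sum_\xi|\xi|^2\varphi\big((t-s)|\xi|^2\big)\,\G_S(s)^2g_\xi(s).
\end{equation}
Let $H(t)$ be the integral of the right-hand side over $s\in(0,t)$. For $\psi\ge0$, with Hardy--Littlewood maximal function $\psi^*$,
\[
\int_0^Te^{-2\lambda t}H(t)\psi(t)\,\dd t\le C\int_0^Te^{-2\lambda s}\G_S(s)^2\sum_\xi g_\xi(s)\,\psi^*(s)\,\dd s .
\]
The maximal operator is bounded on $L^{(q/2)'}$. By duality,
\[
\|e^{-2\lambda t}H\|_{L^{q/2}(0,T)}\le C\big\|e^{-\lambda s}|\sigma|_\gamma\G_Sv\big\|_{L^q(0,T;X)}^2 .
\]
The Burkholder--Davis--Gundy inequality, applied for each fixed $t$, now gives the first term in (a). For $1<t-s\le T$ we have $\|S(t,s)\|_{Z\to X}\le C$, and the weight supplies a factor $e^{-\lambda}$. This gives the second term.

In Section \ref{sec:main} we use \eqref{eq:major} for the pairs $(S_j,\sigma^{(j)})$. The times $s\in E_j$, which include those where $\sigma^{(j)}(s)\ne\sigma(s)$, contribute at most $C\|\one_{E_j}v\|_{2,0}\to0$, by (a). For $s\notin E_j$ the functions $g_\xi(s)$ do not depend on $j$. By \eqref{eq:unif}, $\G_{S_j}(s)^2g_\xi(s)$ is then at most $c_0^2|\sigma(s)|_\gamma^{-2}g_\xi(s)$, read as $0$ if $\sigma(s)=0$. This is the majorant independent of $j$.

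\smallskip
(b) For $\Theta$, the estimate \eqref{eq:major} holds for all $t>s$ with $1$ in place of $\G_S$. This gives the bound in $\Lb^p_T$, with a constant independent of $T$. For the supremum in time we use the factorization formula \cite{DKZ} with $a=1/100$:
\begin{align*}
\M_\Theta v(t)&=\frac{\sin\pi a}\pi\int_0^t(t-t')^{a-1}\Theta(t,t')\,y(t')\,\dd t',\\
y(t')&=-\sum_k\int_0^{t'}(t'-s)^{-a}\Theta(t',s)\LL_{\sigma_k(s)}v_s\,\dd W^k_s .
\end{align*}
We have $\|\Theta(t,s)\|_{Z\to V}\le C(t-s)^{-19/40}e^{-(t-s)/2}$, and $a+\frac{19}{40}<\frac12$. By the Burkholder--Davis--Gundy and Young inequalities, the norm of $y$ in $L^p(\Omega\times(0,T);V)$ is at most $C\||\sigma|_\gamma v\|_{p,0}$. Since $a>1/p$ and $\|\Theta(t,s)\|_{V\to V}\le e^{-(t-s)}$, the outer integral maps $L^p(0,T;V)$ into $C([0,T];V)$, with norm independent of $T$.

Finally, suppose that $\Theta_n\to\Theta$. For each $\xi$, the symbols $\Theta_n(t,0;\xi)$ are monotone in $t$ and converge pointwise to a positive continuous function. They therefore converge uniformly on $[0,T]$, and so do their ratios $\Theta_n(t,s;\xi)$. Dominated convergence in the estimates above gives $\M_{\Theta_n}v\to\M_\Theta v$ in $\Lb^p_T$, and $y_n\to y$ in $L^p(\Omega\times(0,T);V)$. Moreover $\Theta_n(t,t')\to\Theta(t,t')$ strongly on $V$, uniformly in $(t,t')$. Convergence in $L^p(\Omega;C([0,T];V))$ follows. \qed

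\end{document}
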